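\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}

\title{{\bf Meromorphic maps of compact complex manifolds have finite entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every dominant meromorphic self-map of a compact complex manifold has finite topological entropy. No K\"ahler assumption is made, the dimension is arbitrary, and a single bound holds on all bimeromorphic models. In particular, all the dimensional preimage entropies of De Th\'elin are finite.
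\end{abstract}

Classification: 37B40, 37F80, 32H50, 03C64.

\section*{Introduction}

Throughout, $X$ is a compact connected complex manifold of dimension $k\geq1$ with a Hermitian form $\omega$, and $f$ is a dominant meromorphic self-map of $X$ with indeterminacy set $I$. Its topological entropy is
$$h_{top}(f)=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log\max\{\#F:\ F\text{ is }(n,\delta)\text{-separated}\},$$
where only points $x$ with $x,f(x),\dots,f^{n-1}(x)\notin I$ are allowed. The derivative of $f$ is unbounded near $I$, so the first question about this number is whether it is finite.

For K\"ahler manifolds this is a theorem of Dinh and Sibony (\cite{DS1}, \cite{DS2}, and \cite{DS3} for correspondences). Following Gromov \cite{Gr}, they bound the number of separated orbits by the volume of the graph of $(f,\dots,f^{n-1})$, and they control this volume by cohomology. Vu \cite{Vu2} extended part of the theory to manifolds with a Hermitian form whose powers are $dd^c$-closed, a class which contains all surfaces. He pointed out in \cite{Vu1} that the corresponding volume bounds were not known in general. The cohomological control is really missing: Xia and Zhang \cite{XZ} showed that on a Hopf threefold the positive forms $\omega+dd^cu$ have unbounded volumes.

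Entropy is nevertheless studied on arbitrary compact complex manifolds. It is in this generality that De Th\'elin \cite{Det} introduced the dimensional preimage entropies $h^{top}_{(m,l)}(f)$, proved that the largest of them is $h_{top}(f)$, and bounded them from below with Lyapounov exponents. Our aim is to bound them from above.

\begin{Thm}\label{th1}
Every dominant meromorphic self-map $f$ of a compact complex manifold satisfies $h_{top}(f)<+\infty$. In particular $h^{top}_{(m,l)}(f)<+\infty$ for $0\leq l\leq m\leq k$.
\end{Thm}

The bound involves only the degree of $f$ and its action on $(1,1)$-forms.

\begin{Def}
A \emph{potential} on a compact complex manifold is a function $\phi\leq0$, defined and smooth outside a nonempty nowhere dense analytic subset $F$, such that $\phi\geq-C(1+|\log d(\cdot,F)|)$ for some $C$.

We let $\lambda(f,\omega)$ be the infimum of the numbers $\lambda\geq2$, at least equal to the topological degree of $f$, for which there are potentials $\phi_\pm$ with
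$$f^*\omega\leq\lambda\omega+dd^c\phi_+,\qquad \omega\leq\lambda f^*\omega+dd^c\phi_-$$
outside a proper analytic subset.
\end{Def}

\begin{Pro}\label{finite}
The number $\lambda(f,\omega)$ is finite.
\end{Pro}

Topological entropy is not a bimeromorphic invariant (see \cite{Gu}). The next statement bounds it on all models at once, as the theorem of Dinh and Sibony does on K\"ahler models.

\begin{Thm}\label{th2}
There is a constant $c_k$, depending only on $k$, such that
$$h_{top}(f')\leq c_k\log\lambda(f,\omega)$$
for every meromorphic self-map $f'$ of a compact complex manifold which is bimeromorphically conjugate to $f$.
\end{Thm}

The proof runs the dynamics in both directions of time, so we work with correspondences.

\begin{Def}
Let $\lambda\geq2$. A \emph{$\lambda$-correspondence} consists of a compact Hermitian manifold $(\Gamma,\omega_\Gamma)$ of dimension $k$, a nonempty reduced divisor $E\subset\Gamma$ with simple normal crossings, and holomorphic maps $\alpha,\beta:\Gamma\to X$ of degrees at most $\lambda$ which are local biholomorphisms outside $E$. We require that on $\Gamma\setminus E$
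\begin{equation}\label{H}
\begin{gathered}
\beta^*\omega\leq\lambda\alpha^*\omega+dd^c\phi_+,\qquad
\alpha^*\omega\leq\lambda\beta^*\omega+dd^c\phi_-,\\
\omega_\Gamma\leq C\alpha^*\omega+dd^c\phi,
\end{gathered}
\end{equation}
for a constant $C$ and potentials $\phi_\pm,\phi$ (with $F=E$) tending to $-\infty$ along $E$.

A \emph{chain} is a sequence $(z_t)$ in $\Gamma$ with $\alpha(z_t)=\beta(z_{t-1})$. We denote by $\Sigma\subset\Gamma^\Zz$ the closure of the set of bi-infinite chains which avoid $E$, and by $\sigma$ the shift.
\end{Def}

Exchanging $\alpha$ and $\beta$ gives another $\lambda$-correspondence, since (\ref{H}) implies $\omega_\Gamma\leq C\lambda\beta^*\omega+dd^c(\phi+C\phi_-)$.

\begin{Pro}\label{reduction}
Let $f'$ be bimeromorphically conjugate to $f$ and let $\lambda>\lambda(f,\omega)$. There is a $\lambda$-correspondence with $h_{top}(f')\leq h_{top}(\sigma|_\Sigma)$.
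\end{Pro}

\begin{Thm}\label{th3}
Every $\lambda$-correspondence satisfies $h_{top}(\sigma|_\Sigma)\leq c_k\log\lambda$.
\end{Thm}

We do not bound the volume of the graphs of the iterates, and we claim nothing about dynamical degrees. Instead, orbits are replaced by pseudo-orbits which stay at distance $r$ from $E$ and make occasional jumps of size $r^{1/w}$. The main estimate says that such a jump multiplies the volume by at most $Cw^{2k}$, \emph{however small $r$ is}. It belongs to the family of Chern--Levine--Nirenberg inequalities \cite{CLN}, and rests on the comparison principle of Bedford and Taylor \cite{BT}. As in Gromov's argument, Lelong's inequality turns it into a count.

It remains to shadow typical chains by pseudo-orbits with few jumps and moderate exponents $w$. The difficulty comes from invariant measures on $\Sigma$ whose chains meet $E$ with positive frequency. We lift such a measure to a space of o-minimal types, where it lives on chains which avoid $E$ but come infinitely close to it. There are at most $2k$ scales of infinitesimals, and we remove them one at a time. Invariant measures on a similar space, a scheme with its constructible topology, were used by Xie \cite{Xie}.

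Section 1 contains the proofs of the two Propositions. Section 2 begins with the tools we need from pluripotential theory and o-minimality, and continues with the proofs of the Theorems.

\section{Proofs of the two properties}

Sums and positive multiples of potentials are potentials. By the \L ojasiewicz inequality, the pull-back of a potential by a surjective holomorphic map between connected manifolds is a potential. A potential also descends along a modification, because the modification is Lipschitz.

\begin{Lem}\label{relative}
Let $\pi:V\to X$ be a surjective holomorphic map, where $(V,\omega_V)$ is a compact connected Hermitian manifold of dimension $k$. There are a constant $C$ and a potential $\phi$ with $\omega_V\leq C\pi^*\omega+dd^c\phi$ outside a proper analytic subset. If $\pi$ is a composition of blow-ups with smooth centers, this subset can be taken to be the preimage of the centers.
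\end{Lem}

\begin{proof}
For one blow-up, with exceptional divisor $D$, choose a metric on $\mathcal O(D)$ whose curvature is negative along the fibers of $\pi$ and for which the canonical section $s_D$ has norm at most $1$. A multiple of $\log\|s_D\|^2$ works. The property passes to compositions.

In general, Hironaka's flattening theorem and Chow lemma \cite{Hi} give a composition of blow-ups with smooth centers $X_1\to X$ such that the component $Z$ of $X_1\times_XV$ which dominates $X$ is finite over $X_1$. Cover $X_1$ by finitely many open sets $U_i$ such that the part of $Z$ over $U_i$ lies in $U_i\times V_i$, where $V_i$ is a finite disjoint union of coordinate balls. Take smooth strictly plurisubharmonic (psh) functions $\psi_i$ on $V_i$ and a partition of unity $(\chi_i)$ subordinate to $(U_i)$. The function $\psi(x,v)=\sum\chi_i(x)\psi_i(v)$ is bounded on $Z$. The Cauchy--Schwarz inequality gives
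$$dd^c\psi\geq c\,\omega_V-C\omega_{X_1}$$
on the regular part of $Z$, with $c>0$. Since $Z\to V$ is a modification, $\psi-\sup\psi$ is a potential on $V$. We conclude by applying the first case to $X_1\to X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Take a smooth modification $\alpha:V\to X$ such that $\beta=f\circ\alpha$ is holomorphic. Both $\alpha^*\omega$ and $\beta^*\omega$ are bounded by a multiple of $\omega_V$. Apply Lemma \ref{relative} to $\alpha$ and to $\beta$, and descend the potentials along $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Let $\pi:X'\dashrightarrow X$ be the conjugacy. Choose a smooth modification $\alpha':\Gamma\to X'$ such that $\alpha=\pi\circ\alpha'$ and $\beta=f\circ\alpha$ are holomorphic. By the definition of $\lambda(f,\omega)$ and Lemma \ref{relative}, the inequalities (\ref{H}) hold, with some $\lambda'<\lambda$, outside a nonempty proper analytic subset $E$. We may suppose that $E$ contains the critical sets of $\alpha$ and $\beta$. After blow-ups with smooth centers over $E$, it becomes a divisor with simple normal crossings. The third inequality survives by the last assertion of Lemma \ref{relative}.

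Let $s$ be the canonical section of $\mathcal O(E)$, with $\|s\|\leq1$. Since $dd^c\log\|s\|^2$ is bounded below by a multiple of $-\omega_\Gamma$, we may replace $\phi$ by $C'\phi+\log\|s\|^2$ with $C'$ large, if we increase $C$. Now $\phi$ tends to $-\infty$ along $E$. Adding $\epsilon\phi$ to $\phi_+$ and $\epsilon(\phi+C\phi_-)$ to $\phi_-$ gives them the same property, and increases $\lambda'$ by $O(\epsilon)$. This yields a $\lambda$-correspondence.

For $x$ outside a countable union of proper analytic subsets of $X'$, the points $\alpha'^{-1}(f'^t(x))$, $t\geq0$, form a chain which extends to a bi-infinite chain avoiding $E$. An $(n,\delta)$-separated set can be perturbed into an $(n,\delta/2)$-separated set of such points. The uniform continuity of $\alpha'$ gives the result.
\end{proof}

\section{Proofs of the Theorems}

We fix a $\lambda$-correspondence. The letters $c,C$ denote positive constants which depend only on it and on the metrics and charts chosen below. The letter $c_k$ denotes constants which depend only on $k$. All of them may change from line to line.

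We embed $X$ and $\Gamma$ real-analytically in Euclidean spaces and use the induced distances. On $\Gamma^n$ we use the maximum of the distances between coordinates. We normalize $dd^c=\frac i{2\pi}\partial\bar\partial$.

\subsection{Pluripotential theory and o-minimality}

\subsubsection{Comparison principle and Lelong's inequality}

We need only the smooth case of the comparison principle.

\begin{Lem}\label{comparison}
Let $K$ be a relatively compact open subset of a complex manifold $Y$. Let $a,g$ be smooth on $Y$ and psh on $K$, with $a>g$ on $K$ and $a=g$ on $\partial K$. Let $R$ be a product of smooth closed semipositive $(1,1)$-forms on $Y$, of bidimension $(q,q)$. Then for $0\leq j\leq q$
$$\int_KR\wedge(dd^ca)^j\wedge(dd^cg)^{q-j}\leq\int_KR\wedge(dd^cg)^q.$$
\end{Lem}

\begin{proof}
Let $\epsilon>0$ be a regular value of $a-g$, and let $K_\epsilon=K\cap\{a-g>\epsilon\}$. If $S$ is a closed positive form of bidimension $(1,1)$ on $K$, then
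$$\int_{K_\epsilon}S\wedge dd^c(a-g)=\int_{\partial K_\epsilon}S\wedge d^c(a-g)\leq0.$$
Let $\epsilon\to0$ and replace the factors $dd^ca$ one at a time.
\end{proof}

For an effective analytic cycle $Z$ of dimension $N$ in an open subset of $\Cc^\ell$, put $\vol(Z)=\int_Z(dd^c|\zeta|^2)^N/N!$. In our applications $N$ is large, and we cannot afford the factor $1/N!$ in Lelong's inequality for a ball. We use a polydisc instead.

\begin{Lem}\label{lelong}
If $Z$ is a cycle in the polydisc $\epsilon\Dd^\ell$ with multiplicity $\nu$ at $0$, then $\vol(Z)\geq\nu(\epsilon^2/8)^N$.
\end{Lem}

\begin{proof}
We may take $\epsilon=1$. Let $\varphi_j=\sum_{i\geq1}|\zeta_j|^{2i}$ and $\varphi=\sum\varphi_j$. Then $\log\varphi$ is a psh exhaustion of $\Dd^\ell$, and $\varphi\sim|\zeta|^2$ at $0$. The monotonicity and comparison theorems for Lelong numbers (\cite{Dem}, Chapter III, \S5 and \S7) give $\int_{Z\cap\{\varphi<t\}}(dd^c\varphi)^N\geq\nu t^N$ for $t>0$. Integrating against $e^{-t}dt$, we get
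$$\int_Ze^{-\varphi}(dd^c\varphi)^N\geq\nu N!.$$
Now $dd^c\varphi_j\leq2(1+\varphi_j)^3dd^c|\zeta_j|^2\leq8e^{\varphi_j}dd^c|\zeta_j|^2$. Each index $j$ occurs at most once in a nonzero term of $(dd^c\varphi)^N$, so $e^{-\varphi}(dd^c\varphi)^N\leq8^N(dd^c|\zeta|^2)^N$.
\end{proof}

\subsubsection{Squared norms}

Let $(V,\omega_V)$ be a compact Hermitian manifold and $M\geq1$. A \emph{form of depth $M$} is a semipositive form $\omega_V+dd^cv$ with $v$ smooth and $-M\leq v\leq0$. A \emph{squared norm} is a smooth function $\varrho\geq0$ which near each of its zeros can be written $|\xi|_h^2$, where $\xi$ is a holomorphic map to some $\Cc^l$ and $h$ is a smooth field of Hermitian inner products on $\Cc^l$.

\begin{Lem}\label{depth}
Let $\varrho$ be a squared norm. There is $c>0$ such that, whenever $M\geq1$ and $e^{-M}\leq\epsilon\leq1$, the form $\eta=\omega_V+c\,dd^c\log(\varrho+\epsilon^2)$ has depth $M$ and satisfies $\eta\geq\omega_V/2$. On a compact subset of an open set where $\varrho=|\xi|^2_h$ we have, with $C$ independent of $\epsilon$,
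$$dd^c|\xi/\epsilon|^2\leq C\eta\quad\text{where }\xi/\epsilon\in\Dd^l,$$
and, if $l=1$, also $dd^c|\epsilon/\xi|^2\leq C\eta$ where $\epsilon/\xi\in\Dd$.
\end{Lem}

\begin{proof}
Suppose $\varrho=|\xi|_h^2$ on $U$. The form $dd^c\log(|\zeta|_h^2+|\zeta_0|^2)$ descends to $U\times\Pp^l$ and is positive on the fibers $\Pp^l$. Over a compact subset of $U$ it is therefore at least $c'\omega_{FS}-C\omega_V$. Pulling back by $p\mapsto(p,[\xi(p):\epsilon])$ gives
$$dd^c\log(\varrho+\epsilon^2)\geq c'dd^c\log(|\xi|^2+\epsilon^2)-C\omega_V.$$
Away from the zeros of $\varrho$ the left side is uniformly bounded, and $-2M\leq\log(\varrho+\epsilon^2)\leq C$ everywhere. The Lemma follows, since $\omega_{FS}$ is comparable to the Euclidean form on the unit polydisc of each affine chart.
\end{proof}

We use three squared norms. The first is $\|s\|^2$, where $s$ is the canonical section of $\mathcal O(E)$. The others, $\rho_X$ on $X\times X$ and $\rho_\Gamma$ on $\Gamma\times\Gamma$, vanish exactly on the diagonal. They are obtained by gluing with a partition of unity the functions $|\chi(x')-\chi(x)|^2$, for $\chi$ in a finite atlas, and the constant $1$ away from the diagonal. Near the diagonal we can take $\xi=\chi(x')-\chi(x)$ for any chart $\chi$, since two such maps differ by an invertible holomorphic matrix.

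Write $\omega$ and $\omega'$ for the pull-backs of $\omega$ by the two projections of $X\times X$, and give $X\times X$ the form $\omega+\omega'$.

\begin{Lem}\label{rho}
There are $A\geq1$ and a smooth function $\rho$ on $X\times X$, comparable to $d(x,x')^2$, such that on $\{\rho<2\}$
$$dd^c\log\rho\geq-A\omega,\qquad dd^c\rho\geq A^{-1}\omega'-A\omega.$$
\end{Lem}

\begin{proof}
By Lemma \ref{depth}, $dd^c\log\rho_X\geq-C(\omega+\omega')$. On the diagonal, the value of $dd^c\rho_X$ on a vector $(v,v')$ is at least $c|v'-v|^2$. Hence $dd^c\rho_X\geq c\,\omega'-C\omega$ near the diagonal. For $C_1$ large, $\rho_1=\rho_Xe^{C_1\rho_X}$ therefore satisfies the first inequality near the diagonal. It also satisfies the second, because $dd^c\rho_1=dd^c\rho_X$ on the diagonal. Take for $\rho$ a large multiple of $\rho_1$.
\end{proof}

\subsubsection{O-minimal fields}\label{ominimal}

Let $\mathcal R$ be the real field with predicates for $X$, $\Gamma$, $E$ and the graphs of $\alpha$ and $\beta$. Its language is finite. It is a reduct of the structure of globally subanalytic sets, so it is o-minimal and polynomially bounded \cite{Dr}. By \emph{definable} we mean definable without parameters, and by a \emph{model} we mean a model of the theory of $\mathcal R$. We use the following facts.

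\medskip
(O1) Every definable set is a Boolean combination of closed definable sets. In a model, the definable closure of a subset is an elementary submodel. Definable closure is a pregeometry, so that each model has a \emph{rank}. A point of a definable set of dimension $d$ generates a model of rank at most $d$. (See \cite{PS}, \cite{Dr2}.)

\medskip
(O2) Let $O$ be a convex subring of a model $R$, with maximal ideal $\mm$. If $R'$ is maximal among the elementary submodels of $R$ contained in $O$, then $O=R'\oplus\mm$. This is a theorem of van den Dries and Lewenberg (\cite{DL}, (2.12)). Their hypothesis, that $O$ is stable under continuous definable functions $R\to R$, follows here from polynomial boundedness.

\medskip
We call such an $R'$ a \emph{section} of $O$. By Zorn's lemma, every elementary submodel contained in $O$, for instance the prime model, extends to a section. The ring $O$ is the convex hull of each of its sections.

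Suppose that $R$ has finite rank and is not archimedean. A strictly increasing sequence of convex subrings gives a strictly increasing sequence of sections, hence of ranks. So $R$ has a largest proper convex subring $O$. If $a\notin O$, the convex hull of $\Zz[a]$ is $R$. Thus $O$ is the set of elements whose powers are bounded in $R$, and
\begin{equation}\label{rankone}
\text{if }0<e\in\mm\text{ and }0<r\in R,\text{ then }e^J<r\text{ for some integer }J\geq1.
\end{equation}

\subsection{Proof of Theorem \ref{th3}}

We first bound the volume of a space of pseudo-orbits. From this bound we deduce a count of pseudo-orbits and a \L ojasiewicz inequality. We then construct pseudo-orbits near typical chains, and finally we estimate the entropy.

For $y\in\Gamma^n$ we write $x'_t=\alpha(y_t)$ and $x_t=\beta(y_t)$. Thus $y$ is a chain when $x'_t=x_{t-1}$ for $2\leq t\leq n$.

\subsubsection{The volume estimate}

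Fix $x_0\in X$, a set $T\subset\{1,\dots,n\}$ containing $1$, and real numbers $M$ and $w_t$ ($t\in T$) with $1\leq w_t\leq M$. For $0\leq j\leq n$, let $Y_j$ be the set of $y\in(\Gamma\setminus E)^j$ such that, for $t\leq j$,
$$x'_t=x_{t-1}\quad(t\notin T),\qquad\rho(x_{t-1},x'_t)<2\quad(t\in T).$$
It is a complex manifold of dimension $k\,\#(T\cap[1,j])$, and $Y_0$ is a point. Put $N=\dim Y_n=k\#T$. Let $G\subset Y_n$ be defined by
$$d(y_t,E)\geq e^{-M}\quad(1\leq t\leq n),\qquad\rho(x_{t-1},x'_t)\leq e^{-M/w_t}\quad(t\in T).$$

Take forms $\eta_t$ of depth $M$ on $\Gamma$ for all $t$, and forms $\kappa_t$ of depth $M$ on $X\times X$ for $t\in T$. Put $\kappa_t=0$ for $t\notin T$. On $Y_n$ consider
$$\Omega_t=y_t^*\eta_t+(x_{t-1},x'_t)^*\kappa_t,\qquad\Omega=\Omega_1+\dots+\Omega_n.$$

\begin{Pro}\label{volume}
With $C$ independent of $n$, $T$, $M$, $x_0$, the $w_t$ and the forms,
$$\int_G\frac{\Omega^N}{N!}\leq\lambda^{(k+2)n}\prod_{t\in T}Cw_t^{2k}.$$
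\end{Pro}

\begin{proof}
There are at most $2^{n+N}$ sequences of nonnegative integers $(n_1,\dots,n_n)$ with sum $N$. Since $\lambda\geq2$, it is enough to prove for each of them that
\begin{equation}\label{mixed}
\int_G\Omega_1^{n_1}\wedge\dots\wedge\Omega_n^{n_n}\leq\lambda^{(k+1)n}\prod_{t\in T}Cw_t^{2k}.
\end{equation}
Put $p_t=\dim Y_t-(n_1+\dots+n_t)$, so that $p_0=p_n=0$. The integrand vanishes if some $p_t$ is negative. It also vanishes if some $p_t>k$. Indeed, the $N-\dim Y_t+p_t$ factors of index greater than $t$ depend only on $(x_t,y_{t+1},\dots,y_n)$, which lies in a manifold of dimension $N-\dim Y_t+k$. So we suppose $0\leq p_t\leq k$ for all $t$.

We construct smooth psh functions $u_t,g_t$ on $Y_t$ with the following properties, for a constant $C_0\geq1$ fixed in Step 1. Pull-backs by the projections between the $Y_j$ are implicit.
\begin{enumerate}
\item[(a)] $dd^cu_t\geq x_t^*\omega$, and $dd^cu_t\geq\Omega_t$ if $n_t>0$.
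\item[(b)] The set $\{u_t\geq g_t\}$ is compact.
\item[(c)] $u_t-g_t\geq C_0M$ on the image of $G$.
\end{enumerate}
We start with $u_0=C_0M$ and $g_0=0$. Along the way we estimate
$$I_t=\int_{\{u_t>g_t\}}(dd^cu_1)^{n_1}\wedge\dots\wedge(dd^cu_t)^{n_t}\wedge(dd^cg_t)^{p_t}.$$
We have $I_0=1$, and $I_n$ is at least the left side of (\ref{mixed}).

Suppose the construction is done up to $t-1$. Write
$$u=u_{t-1},\quad g=g_{t-1},\quad v=u-g,\quad p=p_{t-1},\quad R=\bigwedge_{j<t}(dd^cu_j)^{n_j},$$
and $q=n_t+p_t$. Thus $q=p$ if $t\notin T$, and $q=p+k$ if $t\in T$. We pass through an intermediate manifold $\widetilde Y$. If $t\notin T$ it is $Y_{t-1}$, on which we put $x'_t=x_{t-1}$. If $t\in T$ it is
$$\widetilde Y=\{(y,x'_t)\in Y_{t-1}\times X:\ \rho(x_{t-1},x'_t)<2\}.$$
We need smooth psh functions $\tilde u,\tilde g$ on $\widetilde Y$ which satisfy (b) and (c), and such that $dd^c\tilde u$ dominates both $x_{t-1}^*\omega$ and $x_t'^*\omega$. We then put
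$$\tilde I=\int_{\{\tilde u>\tilde g\}}R\wedge(dd^c\tilde g)^q.$$
If $t\notin T$ we take $\tilde u=u$ and $\tilde g=g$, so $\tilde I=I_{t-1}$. The case $t\in T$ is Step 2.

\medskip
{\bf Step 1: from $\widetilde Y$ to $Y_t$.} We put
$$u_t=\lambda_t\tilde u+h_t,\qquad g_t=\lambda_t\tilde g.$$
If $n_t=0$, we take $\lambda_t=\lambda$ and $h_t=\phi_+(y_t)$. If $n_t>0$, we take $\lambda_t=C_1$ and
$$h_t=C_2\phi(y_t)+v_t+v'_t,$$
where $v_t,v'_t$ are the functions with values in $[-M,0]$ which define $\eta_t,\kappa_t$ (and $v'_t=0$ if $t\notin T$). By (\ref{H}), property (a) holds for suitable constants $C_1\geq2$ and $C_2>0$.

In both cases $h_t\leq0$, and $h_t\to-\infty$ as $y_t\to E$. So $\{u_t\geq g_t\}$ projects into the compact set $\{\tilde u\geq\tilde g\}$, and $h_t$ is bounded below on it. This gives (b). By the definition of a potential, $h_t\geq-C_0M$ on $G$ for some constant $C_0\geq1$. This fixes $C_0$, and (c) follows from $\lambda_t\geq2$.

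The map $Y_t\to\widetilde Y$ is a local biholomorphism with at most $\lambda$ points in each fiber, and it sends $\{u_t>g_t\}$ into $\{\tilde u>\tilde g\}$. By Lemma \ref{comparison},
\begin{equation}\label{step}
I_t\leq\int_{\{u_t>g_t\}}R\wedge(dd^cg_t)^q\leq\lambda\,\lambda_t^q\,\tilde I.
\end{equation}

\medskip
{\bf Step 2: a jump.} Let $t\in T$. Write $\rho=\rho(x_{t-1},x'_t)$, $\omega=x_{t-1}^*\omega$ and $\omega'=x_t'^*\omega$. Take $A$ from Lemma \ref{rho} and $b=C_3w_t$ with $C_3\geq A+1$. Put
$$\psi=e^{-Av}+\rho,\qquad H=Au+\log\psi=\log(e^{Ag}+\rho e^{Au}),$$
$$\tilde u=bAu+A(\rho-2),\qquad\tilde g=bH.$$
By Lemma \ref{rho} and (a), the function $Au+\log\rho$ is psh, so $H$ is psh. Also $dd^c\tilde u\geq\omega+\omega'$. We have
$$\tilde u-\tilde g=A(\rho-2)-b\log\psi.$$
Thus $\{\tilde u\geq\tilde g\}$ lies in $D=\{\psi<1\}$. This set is contained in $\{v>0,\ \rho<1\}$, so it is relatively compact in $\widetilde Y$, and (b) holds. On $G$ we have $\psi\leq2e^{-M/w_t}$ and $M/w_t\geq1$, so
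$$\tilde u-\tilde g\geq(1-\log2)C_3M-2A\geq C_0M$$
if the constant $C_3$ is large. This gives (c).

We claim that
\begin{equation}\label{jump}
\tilde I\leq Cw_t^{2k}I_{t-1}.
\end{equation}
Fix a smooth function $\theta$ on $[0,+\infty)$ equal to $\log$ on $[1/2,+\infty)$, and put $H'=Au+\theta(\psi)$. Then $H-H'$ has compact support in $D$. By Stokes' formula,
$$\tilde I\leq b^q\int_DR\wedge(dd^cH)^q=b^q\int_DR\wedge(dd^cH')^q.$$
To bound $dd^cH'$, consider $U=u+(e^{-Av}-1)/A$ on $K=\{v>0\}\subset Y_{t-1}$. There
$$dd^cU=(1-e^{-Av})dd^cu+e^{-Av}dd^cg+Ae^{-Av}dv\wedge d^cv\geq Ae^{-Av}dv\wedge d^cv.$$
Put $a=(u+g+U)/3$. The derivatives of $\theta$ are bounded on $[0,1]$, those of $\rho$ are bounded on $X\times X$, and $\omega\leq dd^cu$. Expanding $dd^c\theta(\psi)$, we obtain
$$\pm dd^cH'\leq C(dd^ca+\omega')\quad\text{on }D.$$
The form $R$ has bidimension $(p,p)$ on $Y_{t-1}$, and $\omega'^{k+1}=0$. Since $q=p+k\leq2k$,
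$$\int_DR\wedge(dd^cH')^q\leq C\int_{K\times X}R\wedge(dd^ca)^p\wedge\omega'^k\leq C\int_KR\wedge(dd^ca)^p.$$
Finally $U-g=v+(e^{-Av}-1)/A$, so $a>g$ on $K$ and $a=g$ on $\partial K$. By Lemma \ref{comparison}, the last integral is at most $I_{t-1}$. This proves (\ref{jump}).

\medskip
We multiply the inequalities (\ref{step}) and (\ref{jump}). When $t\notin T$ and $n_t=0$, the factor in (\ref{step}) is at most $\lambda^{k+1}$. There are at most $(k+1)\#T$ other indices, and for them it is at most $C$. This gives (\ref{mixed}).
\end{proof}

\subsubsection{Counting pseudo-orbits}

Let $\Lambda\geq\Lambda_0$ be a parameter, where $\Lambda_0\geq1$ is a constant large enough to absorb the logarithms of the constants $C$ below. Let $r_0$ be a small positive rational constant.

\begin{Def}
A \emph{pattern} of length $n$ is a family $\ww=(w_t)_{t\in T}$ of positive integers, with $T\subset\{2,\dots,n\}$. Its \emph{price} is $|\ww|=\sum_{t\in T}(\Lambda+\log w_t)$. A \emph{$\ww$-pseudo-orbit of level $r\in(0,1)$} is a point $y\in\Gamma^n$ such that $d(y_t,E)\geq r$ for all $t$ and, for $2\leq t\leq n$,
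$$x'_t=x_{t-1}\quad(t\notin T),\qquad d(x'_t,x_{t-1})\leq r^{1/w_t}\quad(t\in T).$$
\end{Def}

To use Lemma \ref{lelong}, we embed pieces of the space of pseudo-orbits as closed submanifolds of a polydisc. Fix finite atlases of $X$ and $\Gamma$, with an equation of $E$ in each chart of $\Gamma$. For $z\in\Gamma^n$, let $\zeta_t$ be one of the charts of $\Gamma$, translated so that $\zeta_t(z_t)=0$, and let $s_t$ be the equation of $E$ in it. If $\beta(z_{t-1})$ and $\alpha(z_t)$ are $r_0$-close, put $\xi_t(y)=\chi(x'_t)-\chi(x_{t-1})$ for a chart $\chi$ of $X$ around these points. When $\xi_1$ is used, we take $x_0=\alpha(z_1)$.

For a small constant $\epsilon_0$, the charts can be chosen so that all points involved stay in fixed compact subsets of them as long as $\zeta_t(y_t)\in\epsilon_0\Dd^k$ for all $t$. There $|\xi_t|$ is comparable to $d(x'_t,x_{t-1})$, and
$$c\,d(\cdot,E)^k\leq|s_t|\leq Cd(\cdot,E).$$

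Given $T\subset\{1,\dots,n\}$ and radii $\epsilon\leq\epsilon_0$, $\epsilon_t$ ($t\in T$) and $\epsilon'$, put
$$\Phi(y)=\left(\Big(\frac{\zeta_t(y_t)}\epsilon\Big)_{t\leq n},\ \Big(\frac{\xi_t(y)}{\epsilon_t}\Big)_{t\in T},\ \Big(\frac{\epsilon'}{s_t(y_t)}\Big)_{t\leq n}\right)\in\Cc^\ell.$$
Let $Z$ be the set of $y\in(\Gamma\setminus E)^n$ in these charts such that $\Phi(y)\in\Dd^\ell$ and $x'_t=x_{t-1}$ for all $t\geq2$ outside $T$. Then $\Phi(Z)$ is a closed submanifold of $\Dd^\ell$, of dimension $N=k\#(T\cup\{1\})$.

Suppose that $\epsilon'$ and the $\epsilon_t$ lie in $[e^{-M},1]$. Let $\eta_t$ be the form given by Lemma \ref{depth} for $(\|s\|^2,\epsilon')$, and $\kappa_t$ the form given for $(\rho_X,\epsilon_t)$. If $1\notin T$, take $\kappa_1=\omega+\omega'$. These forms do not depend on $z$, and on $Z$
\begin{equation}\label{dom1}
dd^c|\Phi|^2\leq C\epsilon^{-2}\Omega.
\end{equation}
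If also $\epsilon\geq e^{-M}$, we can replace $\eta_t$ by its mean with the form given for $(\rho_\Gamma,\epsilon)$, restricted to $\{z_t\}\times\Gamma$. With these forms of depth $M$ we have on $Z$
\begin{equation}\label{dom2}
dd^c|\Phi|^2\leq C\Omega.
\end{equation}

\begin{Pro}\label{count}
Let $e^{-\Lambda}\leq\delta\leq1$. Let $\ww$ be a pattern of length $n$, and suppose that $r\leq r_0$ and $r^{1/w_t}\leq r_0$ for $t\in T$. A family of $\ww$-pseudo-orbits of level $r$ with mutual distances at least $\delta$ has at most
$$C(r,\delta)\,\lambda^{(k+2)n}e^{3k|\ww|}$$
elements.
\end{Pro}

\begin{proof}
Around each element $z$ of the family, form the set $Z$ with
$$\epsilon=c\delta,\qquad\epsilon_t=r^{2/(3w_t)},\qquad\epsilon'=r^{k+1}.$$
If $c$ is small these sets are disjoint. Since $r_0$ is small, all coordinates of $\Phi(z)$ have modulus at most $1/2$. Lemma \ref{lelong} gives $\vol(\Phi(Z))\geq32^{-N}$.

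Put $M=(k+2)\log(1/r)$. On $Z$ we have $d(y_t,E)\geq e^{-M}$, and $\rho(x_{t-1},x'_t)\leq r^{1/w_t}$ for $t\in T$. Since $\epsilon_0$ is small, we also have $\rho(x_0,x'_1)\leq e^{-1}$ on $Z$ for some $x_0$ in a fixed finite subset of $X$. So $Z$ lies in the set $G$ associated with $x_0$ and $T\cup\{1\}$, with weights $(k+2)w_t\leq M$ for $t\in T$ and weight $M$ for $t=1$. By (\ref{dom1}) and Proposition \ref{volume}, the family has at most
$$(C\delta^{-2})^N\lambda^{(k+2)n}M^{2k}\prod_{t\in T}Cw_t^{2k}$$
elements. Each $t\in T$ contributes a factor $C\delta^{-2k}w_t^{2k}\leq e^{3k(\Lambda+\log w_t)}$.
\end{proof}

\subsubsection{The cost of a chain}

\begin{Def}
Let $z$ be a chain of length $n$, $\ww$ a pattern and $W$ a positive integer. A \emph{$(\ww,W)$-approximation of $z$ of level $r$} is a $\ww$-pseudo-orbit $y$ of level $r$ with $d(y,z)\leq r^{1/W}$. The price of the pair $(\ww,W)$ is $|\ww|+\Lambda+\log W$. The \emph{cost} $\gamma_n(z)$ is the least price of a pair for which $z$ has approximations of all sufficiently small levels.
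\end{Def}

There are two elementary constructions.

\medskip
(E1) A chain of length one has an $(\emptyset,2)$-approximation of every level $r\leq r_0^2$, because $E$ has normal crossings. The price is at most $2\Lambda$.

\medskip
(E2) Cut a chain into consecutive blocks. Suppose the $i$-th block has a $(\ww^i,W_i)$-approximation of level $r$, with $r^{1/W_i}\leq r_0$. Let $B$ be the sum of the prices of these pairs. Then the concatenation is a $(\ww,\max W_i)$-approximation of level $r$, with $|\ww|\leq2B$. Indeed $\alpha$ and $\beta$ are Lipschitz, so we can use the exponent $2\max(W_i,W_{i+1})$ at each junction.

\medskip
In particular $\gamma_n\leq6\Lambda n$. This is not enough, because Proposition \ref{count} forces $\Lambda$ to be large when $\delta$ is small. We need a bound on the mean cost which does not depend on $\Lambda$. The key is that a rate of convergence at a single time gives a rate at all times.

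\begin{Pro}\label{anchor}
Let $z$ be a chain of length $n$, $\ww$ a pattern, $1\leq t_0\leq n$, and $w_0$ a positive integer. Suppose that for every $\epsilon>0$ there is a $\ww$-pseudo-orbit $y$ of some level $r<\epsilon$ with
$$d(y,z)<\epsilon\quad\text{and}\quad d(y_{t_0},z_{t_0})\leq r^{1/w_0}.$$
Then $\gamma_n(z)\leq c_k(n\log\lambda+|\ww|+\Lambda+\log w_0)$.
\end{Pro}

\begin{proof}
Suppose first that $t_0=1$. Put $T'=T\cup\{1\}$, $w_1=w_0$, $x_0=\alpha(z_1)$ and $N=k\#T'$. Let
$$Q=\max_{t\in T'}w_t,\qquad a_t=\lfloor Q/w_t\rfloor\geq1,\qquad b=3kQ.$$
Thus $1\leq b/a_t\leq6kw_t$. Consider the points
\begin{equation}\label{family}
\left(\tau,\ (\zeta_t(y_t))_{t\leq n},\ \Big(\frac{\xi_t(y)}{\tau^{a_t}}\Big)_{t\in T'},\ \Big(\frac{\tau^b}{s_t(y_t)}\Big)_{t\leq n}\right)
\end{equation}
which lie in $\epsilon_0\Dd^{1+\ell}$, where $\tau\in\Cc^*$, $y\in(\Gamma\setminus E)^n$, and $x'_t=x_{t-1}$ for $t\notin T'$. They form a manifold of dimension $N+1$ on which $\tau$ is a submersion. Clearing denominators shows that it is the part $\{\tau\neq0\}$ of an analytic subset of the polydisc. So its closure $\mathcal V$ is analytic of pure dimension $N+1$, and $\tau$ vanishes identically on no component of $\mathcal V$.

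The origin belongs to $\mathcal V$. Indeed, take the pseudo-orbits of the hypothesis and $\tau=r^{1/(2Q)}$. Then $|\xi_t|\leq C\tau^{2a_t}$ and $|s_t|\geq c\tau^{2kQ}$, so (\ref{family}) tends to $0$.

Let $\mathcal V_0$ be the divisor of $\tau$ on $\mathcal V$, seen as a cycle in $\epsilon_0\Dd^\ell$, and let $\nu\geq1$ be its multiplicity at $0$. We bound $\nu$. For small $\tau>0$, the fiber $\mathcal V_\tau$ is $\epsilon_0\Phi(Z)$, for the set $T'$ and the radii
$$\epsilon=\epsilon_0,\qquad\epsilon_t=\epsilon_0\tau^{a_t},\qquad\epsilon'=\tau^b/\epsilon_0.$$
These lie in $[e^{-M},1]$ for $M=2b\log(1/\tau)$. On $Z$ we have $d(y_t,E)\geq e^{-M}$ and $\rho(x_{t-1},x'_t)\leq\tau^{a_t}$ for $t\in T'$. So $Z\subset G$ for the weights $2b/a_t\leq12kw_t$. By (\ref{dom2}) and Proposition \ref{volume},
$$\vol(\mathcal V_\tau)\leq\epsilon_0^{2N}\lambda^{(k+2)n}\prod_{t\in T'}Cw_t^{2k}.$$
The right side does not depend on $\tau$. The currents $[\mathcal V_\tau]$ converge to $\mathcal V_0$ by the Poincar\'e--Lelong formula, so it bounds $\vol(\mathcal V_0)$ too. Lemma \ref{lelong} gives
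\begin{equation}\label{nu}
\nu\leq\lambda^{(k+2)n}\prod_{t\in T'}Cw_t^{2k}.
\end{equation}

A generic linear map $L:\Cc^\ell\to\Cc^N$ is finite of degree $\nu$ on the germ of cycle $(\mathcal V_0,0)$. Hence $(\tau,L):(\mathcal V,0)\to(\Cc^{N+1},0)$ is finite, and it has degree $\nu$ by the projection formula. Each coordinate on $(\mathcal V,0)$ is then a root of a monic polynomial of degree $\nu$ whose other coefficients are holomorphic in $(\tau,L)$ and vanish at $0$. So for every small $\tau>0$, a point of this germ above $(\tau,0)$ has all its coordinates $O(\tau^{1/\nu})$. For small $\tau$, the corresponding $y$ satisfies
$$d(y_t,E)\geq\tau^b,\qquad d(x'_t,x_{t-1})\leq\tau^{a_t}\quad(t\in T),\qquad d(y,z)\leq\tau^{1/(2\nu)}.$$
It is a $(6k\ww,2b\nu)$-approximation of $z$ of level $\tau^b$. By (\ref{nu}), the price of this pair obeys the stated bound.

If $t_0>1$, apply the first case to $(z_{t_0},\dots,z_n)$. Apply it also to $(z_{t_0},z_{t_0-1},\dots,z_1)$, which is a chain for the correspondence with $\alpha$ and $\beta$ exchanged. Remove the point of index $t_0$ from the second approximation and concatenate by (E2).
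\end{proof}

\subsubsection{Construction of pseudo-orbits near typical chains}

For a bi-infinite chain we write $\gamma_n(z)=\gamma_n(z_1,\dots,z_n)$. For an invariant probability measure $\mu$ we put
$$\gamma(\mu)=\inf_{n\geq1}\frac1n\int\gamma_n\,d\mu.$$

\begin{Pro}\label{cheap}
For every ergodic probability measure $\mu$ on $\Sigma$ and every $\Lambda\geq\Lambda_0$, we have $\gamma(\mu)\leq c_k\log\lambda$.
\end{Pro}

\begin{proof}
For fixed $n$, only finitely many pairs have price at most $6\Lambda n$. So $\gamma_n$ takes finitely many values, on definable sets, and it makes sense for chains with coordinates in any model. For fixed integer data, (E1), (E2) and Proposition \ref{anchor} are first-order statements. They therefore hold in every model.

\medskip
{\bf Step 1: lifting $\mu$.} Let $S$ be the space of complete types, without parameters, of bi-infinite chains. It is compact and metrizable, the shift acts on it by a homeomorphism, and the $\gamma_n$ are continuous on it. The real standard part defines a continuous equivariant map $\st:S\to\Gamma^\Zz$. For $p\in S$, let $z$ be a realization of $p$ and let $R_p$ be the definable closure of its coordinates. We identify $R_{\sigma p}$ with $R_p$.

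Let $S_0$ be the closure of the set of types of real chains which avoid $E$. Then $\st(S_0)=\Sigma$, so $\mu$ lifts to an ergodic measure $P_0$ on $S_0$. Each condition $z_t\notin E$ is open and closed in $S$, so it holds on all of $S_0$. This has two consequences for $p\in S_0$. First, $z$ is its own $(\emptyset,1)$-approximation at all small levels in $R_p$. Hence $\gamma_n(p)=\Lambda$, and
$$\gamma(P_0)=0.$$
Second, $\alpha$ and $\beta$ have finite fibers on $\Gamma\setminus E$, so $z_{t\pm1}$ lies in the definable closure of $z_t$. Hence $R_p$ is generated by $z_0$, and has rank at most $2k$.

\medskip
{\bf Step 2: removing one scale.} Let $P$ be an ergodic measure on $S$ such that $R_p$ has finite rank almost surely. This rank is almost surely constant, and $R_p$ is either almost surely archimedean or almost surely not. Suppose that it is not.

Let $O_p$ be the largest proper convex subring of $R_p$, and $\mm_p$ its maximal ideal. The coordinates of $z$ are bounded by integers, so they lie in $O_p$. A section $R'$ of $O_p$ gives a sequence $\bar z$ with coordinates in $R'$, congruent to $z$ modulo $\mm_p$. For a closed definable set $F$, involving finitely many coordinates, we have $d(\bar z,F)\in R'$. Therefore
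\begin{equation}\label{closed}
\bar z\in F\iff d(z,F)\in\mm_p.
\end{equation}
Thus $\bar z$ is a chain, and by (O1) its type $\bar p$ does not depend on the section. The map $p\mapsto\bar p$ commutes with the shift, and $\st(\bar p)=\st(p)$. Since $R_{\bar p}\subset R'\subsetneq R_p$, the rank strictly decreases.

All these constructions are Borel. Indeed, the elements of $R_p$ are the values $g_i(z)$ of a fixed countable list of definable functions, and any formula in finitely many $g_i(z)$ defines an open and closed subset of $S$. So conditions which quantify over integers and finite tuples of $R_p$ are Borel. This covers the rank, and membership in $O_p$ or $\mm_p$ by the description of $O_p$ in \S\ref{ominimal}. It also covers quantification over sections, since each section is generated by a finite tuple.

The image $\bar P$ of $P$ under $p\mapsto\bar p$ is therefore an ergodic measure on $S$, of smaller rank, with $\st_*\bar P=\st_*P$.

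\medskip
{\bf Step 3: the cost of removing one scale.} We prove that
\begin{equation}\label{induction}
\gamma(\bar P)\leq c_k(\gamma(P)+\log\lambda).
\end{equation}
Fix $m\geq1$. For almost every $p$ choose:
\begin{itemize}
\item a pair of price $\gamma_m(p)$ and an element $r(p)>0$ of $R_p$, such that $(z_1,\dots,z_m)$ has approximations for this pair at all levels $0<r<r(p)$ in $R_p$;
\item an element $e(p)>0$ of $\mm_p$ such that $d(z_1,\bar z_1)\leq e(p)$ for some section.
\end{itemize}
Taking the first possible choices in fixed lists makes them Borel. By (\ref{rankone}) there is a least integer $J(p)\geq1$ with $e(p)^{J(p)}<r(p)$. Fix $J$ such that $P(J(p)>J)\leq1/(2\Lambda)$, and call $p$ \emph{good} if $J(p)\leq J$. Put $\Pi(p)=\gamma_m(p)$ if $p$ is good, and $\Pi(p)=2\Lambda m$ otherwise. Then
$$\int\Pi\,dP\leq\int\gamma_m\,dP+m.$$

Let $n=qm$. For $0\leq i<q$ put $p_i=\sigma^{im}p$, and let $B(p)=\sum_i\Pi(p_i)$. We claim that
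\begin{equation}\label{pointwise}
\gamma_n(\bar p)\leq c_k\big(n\log\lambda+B(p)+\Lambda+\log(2J)\big).
\end{equation}
If no $p_i$ is good, this follows from $\gamma_n\leq6\Lambda n$. Otherwise, let $j$ be an index for which $e(p_j)$ is smallest among the good $p_i$, and put
$$r=e(p_j)^J\in\mm_p.$$
Then $r<r(p_i)$ for every good $p_i$. Cut $(z_1,\dots,z_n)$ into $q$ blocks of length $m$. Approximate the good blocks at level $r$ with their chosen pairs, and treat the points of the other blocks one by one with (E1). All roots of $r$ lie in $\mm_p$. So (E2) gives a $\ww$-pseudo-orbit $y$ of level $r$, congruent to $z$ modulo $\mm_p$, with $|\ww|\leq2B(p)$.

Now use a section $R'$ associated with $e(p_j)$. Put $t_0=jm+1$, and let $W$ be the integer in the pair chosen for $p_j$. Then
$$d(y_{t_0},\bar z_{t_0})\leq r^{1/W}+r^{1/J}\leq r^{1/w_0},\qquad w_0=2JW,$$
and $\log w_0\leq B(p)+\log(2J)$. Moreover $r$ and the distances $d(y_t,\bar z_t)$ lie in $\mm_p$, so they are smaller than every positive $\epsilon\in R'$.

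For each such $\epsilon$, the existence of $r$ and $y$ as in the hypothesis of Proposition \ref{anchor}, for the chain $(\bar z_1,\dots,\bar z_n)$, is a formula with parameters in $R'$. We have just checked it in $R_p$, so it holds in the elementary submodel $R'$. Proposition \ref{anchor}, applied in $R'$, gives (\ref{pointwise}).

Integrate (\ref{pointwise}), divide by $n$, and let $q\to\infty$ with $m$ and $J$ fixed. We obtain
$$\gamma(\bar P)\leq c_k\Big(\log\lambda+\frac1m\int\gamma_m\,dP+1\Big).$$
Since $m$ is arbitrary and $\lambda\geq2$, this proves (\ref{induction}).

\medskip
{\bf Step 4: return to real chains.} Start from $P_0$ and repeat Step 2. The model of rank $0$ is a subfield of $\Rr$. So after at most $2k$ steps we reach a measure $P$ with $\st_*P=\mu$ for which $R_p$ is almost surely archimedean. By (\ref{induction}), $\gamma(P)\leq c_k\log\lambda$.

An archimedean field has no nonzero infinitesimals. As in (\ref{closed}), $z$ and $\st(p)$ then belong to the same closed definable sets, so they have the same type by (O1). Hence $\gamma(\mu)=\gamma(P)$.
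\end{proof}

\subsubsection{End of the proof}

By the variational principle on the compact space $\Sigma$, it is enough to bound $h_\mu(\sigma)$ for an ergodic measure $\mu$. Fix $0<\delta<1$ and take $\Lambda=\max(\Lambda_0,\log(1/\delta))$. By Proposition \ref{cheap} there is $m$ with
$$\int\gamma_m\,d\mu\leq c_km\log\lambda.$$

For $z\in\Sigma$, choose the first pair in a fixed list which realizes $\gamma_m(z)$. Only finitely many pairs occur. Let $W_*\geq2$ be a bound for all the integers in them. Take a real number $r>0$ so small that $r^{1/(2W_*)}\leq\min(r_0,\delta)$ and that, outside a set of measure at most $1/\Lambda$, the block $(z_1,\dots,z_m)$ has an approximation of level $r$ for its chosen pair. Put $\Pi=2\Lambda m$ on the exceptional set and $\Pi=\gamma_m$ elsewhere. Then $\int\Pi\,d\mu\leq c_km\log\lambda$.

Let $n=qm$. By (E1) and (E2), for every $z\in\Sigma$ the chain $(z_1,\dots,z_n)$ is within $\delta$ of a $\ww$-pseudo-orbit of level $r$, with all $w_t\leq2W_*$ and
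$$|\ww|\leq2\sum_{i<q}\Pi(\sigma^{im}z).$$
By Markov's inequality, $|\ww|\leq\Delta n$ on a set $\Sigma_n$ of measure at least $3/4$, where $\Delta=c_k\log\lambda$. The number of patterns of length $n$ and price at most $\Delta n$ is at most
$$e^{2\Delta n}\sum_{\ww}e^{-2|\ww|}\leq e^{2\Delta n}\Big(1+\sum_{w\geq1}w^{-2}\Big)^n\leq3^ne^{2\Delta n}.$$
For each pattern which occurs, apply Proposition \ref{count} to a maximal $\delta$-separated family of pseudo-orbits. We find that $\Sigma_n$ is covered by at most
$$C(r,\delta)\,3^n\lambda^{(k+2)n}e^{(3k+2)\Delta n}\leq C(r,\delta)\lambda^{c_kn}$$
sets of the form $\{z:\ d(z_t,y_t)\leq2\delta\text{ for }1\leq t\leq n\}$.

Give $\Sigma$ the distance $\sup_t2^{-|t|}d(z_t,z'_t)$. Each of these sets is covered by a number of Bowen balls of length $n$ and radius $5\delta$ which is bounded independently of $n$. By Katok's formula (\cite{Ka}, Theorem 1.1), $h_\mu(\sigma)$ is the limit as $\delta\to0$ of the lower exponential growth rate of the number of such balls needed to cover a set of measure $1/2$. Since $r$ does not depend on $n$, and $c_k$ does not depend on $\delta$, we get $h_\mu(\sigma)\leq c_k\log\lambda$. This proves Theorem \ref{th3}. \qed

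\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

Proposition \ref{reduction} and Theorem \ref{th3} give $h_{top}(f')\leq c_k\log\lambda$ for every $\lambda>\lambda(f,\omega)$. This is Theorem \ref{th2}. With Proposition \ref{finite} and $f'=f$, it shows that $h_{top}(f)$ is finite. Finally, the three properties proved in Section 1 of \cite{Det} give
$$h^{top}_{(m,l)}(f)\leq h^{top}_{(m,0)}(f)\leq h^{top}_{(k,0)}(f)=h_{top}(f),$$
which completes the proof of Theorem \ref{th1}. \qed

\begin{Rem}
Applying Theorem \ref{th2} to $f^n$, on a smooth model of the graph of $(f,\dots,f^{n-1})$, gives
$$h_{top}(f)\leq c_k\inf_{n\geq1}\frac1n\log\lambda(f^n,\omega).$$
In particular the entropy vanishes when $\lambda(f^n,\omega)$ grows subexponentially. The constant $c_k$ given by the proof is large, and we do not know its best value.
\end{Rem}

\end{document}
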